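\documentclass[10pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{itheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{rema}{Remark}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\ga}{\mathfrak{a}}\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}

\title{Asymptotically good Mordell--Weil lattices\\ and the Minkowski--Hlawka bound}
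\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract --}
We prove that the Mordell--Weil lattices of elliptic curves over rational function fields $\F_q(t)$ include an asymptotically good family of sphere packings. For every prime $\ell\ge5$ and a set of primes $p$ of positive lower density, there is a supersingular curve $y^2=P(x)$ over $\F_{p^2}$ such that the Mordell--Weil lattice of $(t^\ell+1)y^2=P(x)$ has rank $n=2\ell-2$ and packing density
\[\Delta>(n+2)\,2^{-n}.\]
This exceeds the Minkowski--Hlawka bound. The classical estimates for the lattices of Elkies and Shioda are of size $n^{-n/12+o(n)}$.

\medskip
\noindent{\it 2020 Math. Subj. Classification:} 11G05, 11H31, 11G10, 11R18, 11R44.

\section*{Introduction}

The rational points of a nonconstant elliptic curve over $\F_q(t)$, taken modulo torsion, form a Euclidean lattice under the N\'eron--Tate height. Around 1990, Elkies \cite{Elk} and Shioda \cite{Shi} found that these \emph{Mordell--Weil lattices} can be very dense, and obtained record sphere packings in many dimensions. Related constructions are due to Gross \cite{Gro} and Dummigan \cite{Dum}, and Leterrier \cite{Let} recently added records in dimensions up to $487$.

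The estimates behind these records deteriorate as the rank $n$ grows. One bounds the minimal height from below by the geometry of the elliptic surface, and the regulator from above by the Birch and Swinnerton-Dyer formula. For the families of Elkies, Shioda and Leterrier this gives a packing density $\Delta\ge n^{-n/12+o(n)}$. By contrast, the Minkowski--Hlawka theorem provides lattices with $\Delta>2^{1-n}$ in every rank $n\geq 2$.

A family of lattices with $n\to\infty$ is \emph{asymptotically good} if $\Delta^{1/n}$ stays bounded away from $0$. Rings of integers, unit groups and divisor groups of global fields all give such families (see the surveys \cite{Oes,Tsf}). To our knowledge, it has remained open whether Mordell--Weil lattices over $\F_q(t)$ do. We show that they do.

The curves we use are those with which Tate and Shafarevich \cite{TS} first produced large ranks. For an elliptic curve $E:y^2=P(x)$ over $\F_q$ and a prime $\ell$, with $q$ prime to $2\ell$, put
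\[E_\ell:\quad (t^\ell+1)\,y^2=P(x),\]
and write $\MW(E_\ell/\F_q(t))$ for its Mordell--Weil lattice.

\begin{itheo}\label{thA}
Let $\ell\ge5$ be a prime. The following holds for all $p$ in a set of primes of positive lower density.
\begin{enumerate}
\item[(i)] There is a supersingular elliptic curve $E/\F_{p^2}$ such that $\MW(E_\ell/\F_{p^2}(t))$ has rank $n=2\ell-2$ and density $\Delta>(n+2)\,2^{-n}$.
\item[(ii)] There is a supersingular elliptic curve $E'/\F_{p}$ such that $\MW(E'_\ell/\F_{p}(t))$ has rank $n=\ell-1$ and density $\Delta>2^{1-n}$.
\end{enumerate}
\end{itheo}

These are the full Mordell--Weil lattices. The one in (i) does not grow over $\overline{\F}_p(t)$, and its rank is the degree of the $L$-function of $E_\ell$, the largest value that the conductor allows.

The reason for Theorem \ref{thA} is that the lattices of the curves $E_\ell$ fill out a large space as $p$ and $E$ vary. Let $\zeta$ be a primitive $\ell$-th root of unity and let $g=(\ell-1)/2$. If a lattice $L$ is a $\Z[\zeta]$-module of rank $2$, the $\Z[\zeta]\otimes\R$-linear automorphisms of $L\otimes\R$ of determinant $1$ form a group $\SL_2(\C)^g$.

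\begin{itheo}\label{thB}
Let $\ell\ge5$ be a prime. There is a lattice $L$, which is a $\Z[\zeta]$-module of rank $2$ with $\zeta$ acting isometrically, such that every lattice $hL$ with $h\in\SL_2(\C)^g$ is, up to similarity, a limit of lattices $\MW(E_\ell/\F_{p^2}(t))$.
\end{itheo}

\begin{rema}
These are existence statements, and the characteristic depends on $\ell$, as it depends on the rank in Shioda's family of rank $2p-2$. We do not decide whether an asymptotically good family exists in a fixed characteristic. Nor do we obtain new packing records: Klartag \cite{Kla} has shown that some lattices have $\Delta\gg n^22^{-n}$. In a spirit close to Theorem \ref{thB}, Pham \cite{Pha} has proved that the rank $3$ Gross lattices of supersingular elliptic curves equidistribute as $p\to\infty$.
\end{rema}

Our method is to control the shape of the lattice directly, instead of estimating its minimum and its determinant separately. For the curve $E^0:y^2=x^3+1$ and $p\equiv-1\bmod 3\ell$, the lattice is an ideal of the cyclotomic field of conductor $3\ell$. Suppose that a prime above $p$ in the real subfield has a generator $\pi$. We express the height pairing and the action of Frobenius, up to finitely many possibilities, in terms of a product $\pi^\theta$ of half of the conjugates of $\pi$. Replacing $E^0$ by an isogenous curve replaces the lattice by a sublattice, cut out by a congruence that involves $\pi^\theta$.

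Now $\theta$ is an element of Stickelberger type, and the nonvanishing of generalized Bernoulli numbers makes it invertible on odd characters. Hence $\pi^\theta$ takes many values modulo large prime powers. Hecke's equidistribution theorem lets us prescribe these values, and there are enough of them to steer the sublattice close to any point of its $\SL_2(\C)^g$-orbit. Finally, Siegel's mean value theorem finds a dense lattice in that orbit. The factor $n+2$ counts roots of unity, by an idea of Venkatesh \cite{Ven}.

Section \ref{s1} relates the lattices to homomorphisms of abelian varieties and describes the effect of an isogeny. Section \ref{s2} gathers the facts on cyclotomic fields that we need. The lattice attached to $E^0$ is computed in \S\ref{s3}, and its congruence sublattices are studied in \S\ref{s4}. Both theorems are deduced in \S\ref{s5}.

\paragraph{Notations}
A lattice is a free $\Z$-module $L$ of finite rank with a positive definite real bilinear form. We write $\det L$ for its Gram determinant and $\Delta(L)$ for its packing density. Two lattices are \emph{similar} if they become isometric after scaling. Similarity classes in rank $n$ carry the quotient topology from $\mathrm{GL}_n(\R)$, for which $\Delta$ is continuous. For a $\Q$-vector space $V$ we put $V_\R=V\otimes\R$.

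\section{The curves of Tate and Shafarevich}\label{s1}

\begin{center}
\emph{From now on, $\ell\ge5$ is a fixed prime and $g=(\ell-1)/2$.}
\end{center}

In this section $p$ is a prime with $p\equiv-1\bmod3\ell$. Let $C/\F_p$ be the smooth projective curve $u^2=t^\ell+1$. It has genus $g$ and a single point $\infty$ at infinity. Let $J$ be its Jacobian. Let $E^0/\F_p$ be the elliptic curve $y^2=x^3+1$, with Frobenius endomorphism $\phi$.

\subsection{Lattices of homomorphisms}

Let $q$ be a power of $p$ and $E/\F_q$ an elliptic curve. We identify $\Hom_{\F_q}(J,E)$ with the group of morphisms $f:C\to E$ such that $f(\infty)=O$, and $\deg f$ always denotes the degree of this morphism. Writing $\dagger$ for the dual with respect to the principal polarizations, we make this group a lattice by setting
\[\langle f,f'\rangle=\tr(f\circ f'^\dagger)\in\Z,\qquad\text{so that}\qquad\langle f,f\rangle=2\deg f.\]
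The next statement is classical (see \cite{TS,Oes}).

\begin{prop}\label{mw}
The lattice $\MW(E_\ell/\F_q(t))$ is similar to $\Hom_{\F_q}(J,E)$.
\end{prop}

\begin{proof}
Sending $(x(t),y(t))$ to $f=(x(t),u\,y(t))$ identifies $E_\ell(\F_q(t))$ with the group of morphisms $f:C\to E$ that change sign under the hyperelliptic involution. This involution fixes $\infty$ and acts as $-1$ on $J$, so the group is $E[2](\F_q)\oplus\Hom_{\F_q}(J,E)$. The naive height $\deg x(t)$ equals $\deg f$. It is therefore a quadratic form, and so is proportional to the N\'eron--Tate height.
\end{proof}

We put
\[\Lambda=\Hom_{\F_{p^2}}(J,E^0),\qquad\Lambda^+=\Hom_{\F_p}(J,E^0).\]

\begin{prop}\label{rank}
The $p^2$-power Frobenius acts as $-p$ on $J$ and on $E^0$. The lattice $\Lambda$ has rank $4g$, and $\det\Lambda$ divides $p^{2g}$.
\end{prop}

\begin{proof}
Since $6\ell$ divides $p+1$, both $C$ and $E^0$ are quotients of the curve $Y^{p+1}=X^{p+1}+1$. This curve has genus $p(p-1)/2$ and $p^3+1$ points over $\F_{p^2}$, so all its Frobenius eigenvalues over $\F_{p^2}$ equal $-p$. Frobenius is semisimple, whence the first assertion. Tate's theorem \cite{Tat} then gives the rank.

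For abelian varieties $A_1,A_2$ over $\F_q$ with Frobenius eigenvalues $a_i$ and $b_j$, Milne \cite[Thm.~3]{Mil} proves that
\[q^{\dim A_1\dim A_2}\prod_{a_i\ne b_j}(1-a_i/b_j)=|\mathrm{Ext}^1(A_1,A_2)|\cdot|\det(\tr(f'_j\circ f_i))|,\]
where $(f_i)$ and $(f'_j)$ are bases of $\Hom(A_1,A_2)$ and $\Hom(A_2,A_1)$, and the group $\mathrm{Ext}^1(A_1,A_2)$ is finite. For $J$ and $E^0$ over $\F_{p^2}$ the product is empty, and the choice $f'_j=f_j^\dagger$ gives the last assertion.
\end{proof}

If $E$ is $\F_{p^2}$-isogenous to $E^0$, then $E$ is supersingular and its Frobenius is also $-p$. Hence every geometric homomorphism $J\to E$ is defined over $\F_{p^2}$.

\subsection{The effect of an isogeny}

For an integer $N\geq1$ prime to $p$ and an endomorphism $c$ of $E^0$ over $\F_{p^2}$, let
\[\Lambda(N,c)=\{f\in\Lambda:\ (\phi-c)\circ f\in N\Lambda\}.\]

\begin{lemm}\label{isog}
There is an elliptic curve $E$, isogenous to $E^0$ over $\F_{p^2}$, such that $\MW(E_\ell/\F_{p^2}(t))$ is similar to $\Lambda(N,c)$. If $c\in\Z$, then $E$ can be defined over $\F_p$ so that $\MW(E_\ell/\F_p(t))$ is similar to $\Lambda(N,c)\cap\Lambda^+$.
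\end{lemm}

\begin{proof}
Let $\Gamma=E^0[N]\cap\ker(\phi-c)$, let $\lambda:E^0\to E=E^0/\Gamma$ be the quotient map, and let $\psi:E\to E^0$ be the isogeny with $\psi\lambda=N$. Then also $\lambda\psi=N$. An element $f\in\Lambda$ has the form $\psi\circ f'$ if and only if $\lambda\circ f$ is divisible by $N$. This happens if and only if $f(J[N])\subset\Gamma$, that is, if and only if $(\phi-c)\circ f$ is divisible by $N$. Thus $f'\mapsto\psi\circ f'$ is an isomorphism from $\Hom_{\F_{p^2}}(J,E)$ onto $\Lambda(N,c)$, and it multiplies degrees by $\deg\psi$.

If $c\in\Z$, then $\Gamma$, $E$ and $\psi$ are defined over $\F_p$, and $f'$ is defined over $\F_p$ exactly when $\psi\circ f'$ is. We conclude by Proposition \ref{mw}.
\end{proof}

\section{Preliminaries on cyclotomic fields}\label{s2}

Let $\zeta$ and $\omega$ be roots of unity of orders $\ell$ and $3$. Put $K=\Q(\zeta)$ and $M=\Q(\zeta,\omega)$, and let $K^+$ and $M^+$ be their maximal real subfields. Then $[M^+:\Q]=2g$ and $M=M^+\otimes_{K^+}K$. We write $\cO$ and $\cO^+$ for the rings of integers of $M$ and $M^+$, and $\Nm$ for the norm from $M^+$ to $\Q$. For a prime $r$ we put $\cO_r=\cO\otimes\Z_r$ and $\cO^+_r=\cO^+\otimes\Z_r$.

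For $j\in(\Z/\ell\Z)^\times$, let $\sigma_j$ be the automorphism of $M$ that fixes $\omega$ and sends $\zeta$ to $\zeta^j$. The restrictions of the $\sigma_j$ to $M^+$ make up the group $G=\Gal(M^+/\Q)$. Let $\tau$ generate $\Gal(M/K)$. On $M^+$ it coincides with $\sigma_{-1}$ and has fixed field $K^+$.

\subsection{An element of Stickelberger type}

In $\Z[G]$, consider
\[\theta=\sum_{j=1}^g\sigma_j^{-1},\qquad\Theta=(1-\tau)\theta.\]
Since $(1+\tau)\theta$ is the sum of all elements of $G$, we have
\begin{equation}\label{half}
x^\theta\cdot\tau(x^\theta)=\Nm(x),\qquad x^{2\theta}=x^\Theta\cdot\Nm(x)
\end{equation}
for every invertible element $x$ of $M^+$ or of $\cO_r^+$.

\begin{lemm}\label{stick}
There is an integer $D\ge1$ with the following property. If $r\nmid2D$ is a prime and $w\in1+r\cO_r^+$ satisfies $w\,\tau(w)=1$, then $w=\varpi^\Theta$ for some $\varpi\in1+r\cO_r^+$.
\end{lemm}

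\begin{proof}
Let $\chi$ be an odd Dirichlet character modulo $\ell$, and let $B_{1,\chi}=\ell^{-1}\sum_{j=1}^{\ell-1}j\chi(j)$. This number is nonzero by Dirichlet's theorem (see \cite[Chap.~4]{Was}). Put $S_i=\sum_{j=1}^gj^i\chi(j)$. Pairing $j$ with $\ell-j$, and then $2j$ with $\ell-2j$, gives
\[\ell B_{1,\chi}=2S_1-\ell S_0=\chi(2)\,(4S_1-\ell S_0).\]
Hence $S_0=(\bar\chi(2)-2)B_{1,\chi}$, and $\bar\chi(\Theta)=2S_0\ne0$. So $\Theta$ is invertible in the factor of $\Q[G]$ on which $\tau=-1$. It follows that $\Theta\Theta'=D(1-\tau)$ for some $\Theta'\in\Z[G]$ and some integer $D\ge1$.

The pro-$r$ group $1+r\cO_r^+$ is a $\Z_r[G]$-module. The element $\varpi=w^{\Theta'/(2D)}$ satisfies $\varpi^\Theta=w^{(1-\tau)/2}=w$.
\end{proof}

\subsection{Prime elements}

\begin{defi}
An element $\pi\in\cO^+$ is \emph{admissible} if $\pi\equiv1\bmod3\ell$ and $p=-\Nm(\pi)$ is a prime number. It is \emph{$\delta$-balanced} if $|\iota(\pi)/\iota'(\pi)|<e^\delta$ for all real embeddings $\iota,\iota'$ of $M^+$.
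\end{defi}

For admissible $\pi$ we have $p\equiv-1\bmod3\ell$. So $p$ splits completely in $M^+$, the conjugates of $\pi$ are pairwise coprime, and $\cO/\pi\cO$ is a field with $p^2$ elements.

\begin{prop}\label{hecke}
Let $N\geq1$ be prime to $3\ell$, let $a\in(\cO^+/N\cO^+)^\times$ and let $\delta>0$. The primes $-\Nm(\pi)$, where $\pi$ is admissible, $\delta$-balanced and congruent to $a$ modulo $N$, have positive lower density.
\end{prop}

\begin{proof}
Take the quotient of the id\`ele class group of $M^+$ by the diagonal $\R_{>0}$ at infinity and by the finite unit id\`eles congruent to $1$ modulo $3\ell N$. Hecke's theorem states that the prime ideals are equidistributed in this compact group (\cite{Hec}; see \cite[Chap.~XV, \S5]{Lan}). Consequently, given an invertible residue class modulo $3\ell N$ and a nonempty open cone in $(M_\R^+)^\times$, the prime ideals with a generator in that class and that cone have positive lower density.

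We take the class that is $1$ modulo $3\ell$ and $a$ modulo $N$, and the cone of $\delta$-balanced vectors with exactly one negative coordinate. Prime ideals of degree greater than one have density zero. For the others, the generator is admissible.
\end{proof}

\section{The lattice attached to $y^2=x^3+1$}\label{s3}

Call \emph{model} a triple $(\ga,\alpha,\beta)$, where $\ga$ is a fractional ideal of $M^+$ and $\alpha,\beta$ are nonzero elements of $M^+$ with $\beta\,\tau(\beta)=1$. The next result isolates the way in which $\Lambda$ depends on $p$. Viewing such lattices as modules over cyclotomic rings goes back to \cite{Gro,Dum}.

\begin{theo}\label{struct}
There is a finite set $\cM$ of models, depending only on $\ell$, with the following property. Let $\pi$ be admissible, and put $p=-\Nm(\pi)$ and $b=\pi^\theta$. Then there are $(\ga,\alpha,\beta)\in\cM$ and a group isomorphism $\Lambda\simeq\ga\cO$ under which:
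\begin{enumerate}
\item[(a)] $\Lambda^+$ corresponds to $\ga$;
\item[(b)] multiplication by $\omega$ is composition with an automorphism of $E^0$ over $\F_{p^2}$;
\item[(c)] composition with $\phi$ is the map $x\mapsto\beta\,b\,\tau(x)$;
\item[(d)] $\langle x,y\rangle=\Tr_{M/\Q}\big(\alpha\,\tau(b)\,x\bar y\big)$.
\end{enumerate}
\end{theo}

The proof occupies the next three subsections.

\subsection{The module structure}

Identify $\F_{p^2}$ with $\cO/\pi\cO$. We obtain automorphisms $[\zeta]:(t,u)\mapsto(\zeta t,u)$ of $C$ and $[\omega]:(x,y)\mapsto(\omega x,y)$ of $E^0$. Both quotient curves have genus $0$, so these automorphisms satisfy the cyclotomic equations on $J$ and on $E^0$. The rules
\[\zeta f=f\circ[\zeta],\qquad\omega f=[\omega]\circ f\]
therefore make $\Lambda$ a module over $\Z[\zeta]\otimes\Z[\omega]=\cO$. It is torsion-free of rank one, by Proposition \ref{rank}. Since $\zeta$ and $\omega$ preserve degrees, $\langle af,f'\rangle=\langle f,\bar af'\rangle$ for all $a\in\cO$.

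Let $f\mapsto\tilde f$ be the action of the nontrivial element of $\Gal(\F_{p^2}/\F_p)$. Its fixed points form $\Lambda^+$, and $\widetilde{af}=\bar a\tilde f$ because $p\equiv-1\bmod3\ell$. Put $\xi=\omega\zeta$. The order of $\xi^2$ is not a prime power, so $\xi-\bar\xi$ is a unit. In the identity
\[f=\frac{\xi\tilde f-\bar\xi f}{\xi-\bar\xi}+\xi\cdot\frac{f-\tilde f}{\xi-\bar\xi},\]
both fractions lie in $\Lambda^+$. Hence $\Lambda=\cO\Lambda^+$.

Choose a nonzero $f_0\in\Lambda^+\otimes\Q$ and identify $M$ with $\Lambda\otimes\Q$ by $x\mapsto xf_0$. Then $\Lambda^+$ is a fractional ideal $\ga$ of $M^+$, and $\Lambda=\ga\cO$. Properties (a) and (b) hold. After rescaling $f_0$, we may assume that $\ga$ belongs to a fixed set of representatives of the ideal classes of $M^+$. The pairing is symmetric and satisfies $\langle x,y\rangle=\langle x\bar y,1\rangle$, so
\[\langle x,y\rangle=\Tr_{M/\Q}(Ax\bar y)\]
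for a unique $A\in M^+$, which is totally positive.

Let $\Phi(f)=\phi\circ f$. We have $\Phi(\zeta f)=\zeta\Phi(f)$ and $\Phi(\omega f)=\omega^{-1}\Phi(f)$, and $\Phi$ preserves $\Lambda^+$. Thus $\Phi(x)=B\tau(x)$ with $B\in M^+$. The relations $\Phi^2=-p$ and $\deg\Phi(f)=p\deg f$ become
\begin{equation}\label{AB}
B\,\tau(B)=-p,\qquad AB^2=p\,\tau(A).
\end{equation}

\subsection{The factorization of Frobenius}

We determine the ideal $\Phi\Lambda$ from the action on differentials, as in the proof of the Shimura--Taniyama formula \cite{ST}.

\begin{lemm}\label{frob}
One has $\Phi\Lambda=b\Lambda$.
\end{lemm}

\begin{proof}
For $f\in\Lambda$, write
\[f^*\Big(\frac{dx}{y}\Big)=\sum_{j=1}^gc_j(f)\,\frac{t^{j-1}dt}{u},\qquad c_j(f)\in\F_{p^2}.\]
Each $c_j$ is additive, and $c_j(\zeta f)=\zeta^jc_j(f)$ and $c_j(\omega f)=\omega c_j(f)$. So $c_j(af)=\sigma_j(a)c_j(f)$ for all $a\in\cO$. For $1\le j\le g$, the element $\sigma_j(b)$ is divisible by $\pi$. Hence the morphism $bf:C\to E^0$ has zero differential.

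If $bf\neq0$, its coordinates are then $p$-th powers $(x_1^p,y_1^p)$ in $\F_{p^2}(C)$. As $E^0$ is defined over $\F_p$, the pair $(x_1,y_1)$ defines an element $f_1\in\Lambda$ with $bf=\Phi(f_1)$. This shows that $b\Lambda\subset\Phi\Lambda$. Both subgroups have index $p^{2g}$ in $\Lambda$, because $[\Lambda:b\Lambda]=\Nm(b)^2=p^{2g}$ and $[\Lambda:\Phi\Lambda]^2=[\Lambda:p\Lambda]=p^{4g}$.
\end{proof}

\subsection{Proof of Theorem \ref{struct}}

Let $\gd$ be the different of $M$, and consider the fractional ideal $\gc=A\ga^2\gd$ of $M$. The dual lattice of $\Lambda$ is $\gc^{-1}\Lambda$. So $\gc$ is an integral ideal of norm $\det\Lambda$, which is at most $p^{2g}$ by Proposition \ref{rank}.

Lemma \ref{frob} says that $B\tau(\ga)\cO=b\,\ga\cO$. Together with \eqref{AB}, this gives
\[\tau(\gc)=p^{-1}AB^2\tau(\ga)^2\gd=p^{-1}b^2\gc.\]
By \eqref{half} we have $b\,\tau(b)=-p$, so that $\tau(b)\,\tau(\gc)=b\,\gc$. Since $b$ and $\tau(b)$ are coprime, $\tau(b)$ divides $\gc$. The ideal $\tau(b)\cO$ has norm $p^{2g}$, and therefore $\gc=\tau(b)\cO$.

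Set $\alpha=A/\tau(b)$ and $\beta=B/b$. Then (c) and (d) hold, and by \eqref{AB},
\[\alpha\cO=\ga^{-2}\gd^{-1},\qquad\beta\,\tau(\beta)=1,\qquad\beta^2=-\tau(\alpha)/\alpha.\]
The first equality determines $\alpha$ from $\ga$ up to a unit of $\cO^+$. Multiplying $f_0$ by a unit $\varepsilon$ of $\cO^+$ leaves $\ga$ unchanged and multiplies $\alpha$ by $\varepsilon^2$. The units form a finitely generated group, so we may arrange that $\alpha$ lies in a finite set independent of $\pi$. The last equality then leaves at most two values for $\beta$. \qed

\section{Congruence sublattices}\label{s4}

The space $M_\R$ is free of rank $2$ over $K_\R$. Let $\cG\simeq\SL_2(\C)^g$ be its group of $K_\R$-linear automorphisms of determinant $1$. In the same way, let $\cG^+\simeq\SL_2(\R)^g$ be the group of $K^+_\R$-linear automorphisms of $M^+_\R$ of determinant $1$. We regard $\cG^+$ as a subgroup of $\cG$ by extending scalars. This section shows that passing to a congruence sublattice can imitate the action of any element of $\cG$.

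\subsection{Transvections}

Put $[x,y]=x\,\tau(y)-\tau(x)\,y$. This pairing on $M$ is $K$-bilinear and alternating, and $\tau$ changes the sign of its values. Let
\[S=\{s\in M^+:\tau(s)=-s\}=K^+s_1,\qquad s_1=(\zeta-\bar\zeta)(\omega-\bar\omega).\]
For $v\in M_\R$ and $s\in S_\R$ we have $s[x,v]\in K_\R$, and
\[T_{v,s}(x)=x+s\,[x,v]\,v\]
defines an element of $\cG$ with inverse $T_{v,-s}$.

\begin{lemm}\label{gen}
The maps $T_{v,s}$ with $v\in M^+_\R$ and $s\in S_\R$ generate $\cG^+$. Together with the maps $T_{\omega v,s}$, they generate $\cG$.
\end{lemm}

\begin{proof}
Write $M_\R=(\C^2)^g$, with one factor for each infinite place of $K$. On a factor, $\tau$ exchanges the two coordinates, $M_\R^+$ is $\R^2$, and $\omega=(\rho,\bar\rho)$ for a primitive cube root of unity $\rho$. Take $v=(a,0)$ and $s=(\lambda,-\lambda)$ on this factor, with $\lambda\in\R$, and zero on the others. Then $T_{v,s}(x_1,x_2)=(x_1-\lambda a^2x_2,\,x_2)$. The choice $a=1$ gives all real upper unipotent matrices. Adding the choice $a=\rho$ gives all complex ones, as $\R+\R\rho^2=\C$. Lower unipotent matrices arise in the same way, and the two kinds generate $\SL_2$ over any field.
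\end{proof}

\begin{lemm}\label{step}
Let $L\subset M$ be a finitely generated subgroup, and let $r\equiv1\bmod3\ell$ be a prime with $L\otimes\Z_r=\cO_r$. Let $\beta\in\cO_r^+$ satisfy $\beta\,\tau(\beta)=1$, and let $\kappa\in\{1,\omega\}$. Every nonempty open subset of $M_\R^+\times S_\R$ contains a pair $(v,s)\in M^+\times S$ such that
\begin{equation}\label{nb}
r^k\,T_{\kappa v,s}(L)=\{x\in L:\ x\equiv\kappa^2\beta w\,\tau(x)\bmod r^{2k}\cO_r\}
\end{equation}
for some $k\ge1$ and some $w\in1+r\cO_r^+$ with $w\,\tau(w)=1$.
\end{lemm}

\begin{proof}
We may assume that the open set is a product $U_1\times U_2$. Since $r$ splits completely, $\cO_r^+=(\Z_r^2)^g$ with $\tau$ exchanging coordinates. So $\beta=v_0/\tau(v_0)$ for a unit $v_0$ of $\cO_r^+$. By weak approximation, choose $v\in M^+\cap U_1$ with $v\equiv v_0\bmod r\cO_r^+$.

Let $\cO_{K^+}$ be the ring of integers of $K^+$. For $a\in\cO_{K^+}$, the map $x\mapsto as_1[x,\kappa v]\kappa v$ preserves $\cO_r$. Hence there is an integer $e\geq1$, prime to $r$, such that $e$ times each of these maps preserves $L$. The set $es_1(1+r\cO_{K^+})$ is a translate of a lattice in $S_\R$. For large $k$ it therefore contains an element $s_0$ with $s:=s_0/r^k\in U_2$. Note that $s_0$ is a unit of $\cO_r^+$.

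Write $T=T_{\kappa v,s}$. Both $T$ and $T^{-1}$ preserve $L\otimes\Z[1/r]$, so the two sides of \eqref{nb} agree away from $r$.

At $r$, put $v'=1/(2s_0\tau(v))$ and $y=v+r^kv'$. These are units of $\cO_r^+$. Since $\kappa\,\tau(\kappa)=1$, we have
\[[\kappa v',\kappa v]=[\kappa v',\kappa y]=1/s_0.\]
This is a unit, so $(\kappa v',\kappa v)$ and $(\kappa v',\kappa y)$ are bases of $\cO_r$ over $\Z[\zeta]\otimes\Z_r$. Moreover,
\[r^kT(\kappa v')=\kappa y,\qquad r^kT(\kappa v)=r^k\kappa v=r^k\kappa y-r^{2k}\kappa v'.\]
Thus $r^kT(\cO_r)$ has basis $(r^{2k}\kappa v',\kappa y)$. It consists of the $x\in\cO_r$ with $[x,\kappa y]\equiv0\bmod r^{2k}$, that is, with
\[x\equiv\kappa^2\,\frac{y}{\tau(y)}\,\tau(x)\bmod r^{2k}.\]
As $y\equiv v_0\bmod r$, the element $w=y/(\beta\,\tau(y))$ has the required properties.
\end{proof}

\subsection{Prescribing the sublattice}

\begin{prop}\label{steer}
Let $(\ga,\alpha,\beta)$ be a model, let $\Omega$ be a nonempty open subset of $\cG$, and let $R\ge1$ be an integer. There exist an element $h\in\Omega$, an integer $N\geq1$ prime to $3\ell R$, to $\ga$ and to $\beta$, a class $a\in(\cO^+/N\cO^+)^\times$ and an element $c\in\Z[\omega]$ such that, for every $\pi\in\cO^+$ congruent to $a$ modulo $N$,
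\begin{equation}\label{target}
\{x\in\ga\cO:\ \beta\,\pi^\theta\tau(x)\equiv cx\bmod N\cO_r\text{ for all primes }r\mid N\}=\sqrt N\,h(\ga\cO).
\end{equation}
The same holds for a nonempty open subset $\Omega$ of $\cG^+$, and then one can take $c\in\Z$.
\end{prop}

\begin{proof}
By Lemma \ref{gen}, $\Omega$ contains a product $T_m\cdots T_1$, where $T_i=T_{\kappa_iv_i,s_i}$ with $v_i\in M_\R^+$, $s_i\in S_\R$ and $\kappa_i\in\{1,\omega\}$. In the case of $\cG^+$ we take all $\kappa_i=1$. The product stays in $\Omega$ when the pairs $(v_i,s_i)$ are moved slightly.

Choose distinct primes $r_1,\dots,r_m\equiv1\bmod3\ell$ that are prime to $2DR$, to $\ga$ and to $\beta$, with $D$ as in Lemma \ref{stick}. Starting from $L_0=\ga\cO$, apply Lemma \ref{step} successively to $L_{i-1}$ and $r_i$. This moves $(v_i,s_i)$ as little as we like and produces $k_i$, $w_i$ and $L_i=r_i^{k_i}T_i(L_{i-1})$. The lemma applies at each step, because $L_i$ differs from $L_{i-1}$ only at $r_i$. Put $h=T_m\cdots T_1\in\Omega$ and $N=\prod_ir_i^{2k_i}$. Then
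\begin{equation}\label{Lm}
\sqrt N\,h(\ga\cO)=L_m=\{x\in\ga\cO:\ x\equiv\kappa_i^2\beta w_i\tau(x)\bmod N\cO_{r_i}\text{ for all }i\}.
\end{equation}

By Lemma \ref{stick}, $w_i=\varpi_i^\Theta$ for a unit $\varpi_i$ of $\cO_{r_i}^+$. Using the Chinese remainder theorem, choose $a$ and $c$ with
\[a\equiv\varpi_i^2,\qquad c\equiv\kappa_i^{-2}\,\Nm(\varpi_i)\pmod{r_i^{2k_i}}\qquad(1\le i\le m).\]
If all $\kappa_i$ equal $1$, we take $c\in\Z$. For $\pi\equiv a\bmod N$, formula \eqref{half} gives $\pi^\theta\equiv w_i\,\Nm(\varpi_i)\bmod N\cO_{r_i}$. The congruences in \eqref{target} are therefore those of \eqref{Lm}, multiplied by the unit $\kappa_i^{-2}\Nm(\varpi_i)$.
\end{proof}

\section{Dense Mordell--Weil lattices}\label{s5}

\subsection{Limits of Mordell--Weil lattices}

For a model $\mu=(\ga,\alpha,\beta)$, endow $M_\R$ with the positive definite form
\[Q_\mu(x)=\sum_{\iota:M\to\C}|\iota(\alpha)|\,|\iota(x)|^2.\]
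Let $L_\mu=\ga\cO$ and $L_\mu^+=\ga$. For $h\in\cG$ and $h^+\in\cG^+$, we view $hL_\mu$ and $h^+L_\mu^+$ as lattices by means of $Q_\mu$. They have ranks $2\ell-2$ and $\ell-1$.

Theorem \ref{struct} does not say which model belongs to a given $\pi$. We deal with this by preparing for all models at once, using different auxiliary primes for each.

\begin{theo}\label{approx}
For each $\mu\in\cM$, let $h_\mu\in\cG$ and $h_\mu^+\in\cG^+$, and let $W_\mu$ and $W_\mu^+$ be neighbourhoods of the similarity classes of $h_\mu L_\mu$ and $h_\mu^+L_\mu^+$. For all $p$ in a set of primes of positive lower density, there are $\mu\in\cM$ and supersingular elliptic curves $E/\F_{p^2}$ and $E'/\F_p$ with
\[\MW(E_\ell/\F_{p^2}(t))\in W_\mu,\qquad\MW(E'_\ell/\F_p(t))\in W_\mu^+.\]
\end{theo}

\begin{proof}
By continuity, there are $\delta>0$ and open neighbourhoods $\Omega_\mu\subset\cG$ of $h_\mu$ and $\Omega_\mu^+\subset\cG^+$ of $h_\mu^+$ with the following property. If $h\in\Omega_\mu$, $h^+\in\Omega_\mu^+$, and $Q$ is a quadratic form on $M_\R$ such that
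\begin{equation}\label{close}
e^{-g\delta}Q_\mu\le Q\le e^{g\delta}Q_\mu,
\end{equation}
then $(hL_\mu,Q)\in W_\mu$ and $(h^+L_\mu^+,Q)\in W_\mu^+$.

Apply Proposition \ref{steer} in turn to each pair $(\mu,\Omega_\mu)$ and each pair $(\mu,\Omega_\mu^+)$, taking for $R$ the product of the moduli already chosen. We obtain $2|\cM|$ invertible residue classes with pairwise coprime moduli. By Proposition \ref{hecke}, the primes $p=-\Nm(\pi)$ for which $\pi$ is admissible, $\delta$-balanced and in all these classes have positive lower density. Fix such a $\pi$. All the moduli are prime to $p$, since $\pi$ is invertible modulo each of them.

Let $\mu=(\ga,\alpha,\beta)$ be the model given by Theorem \ref{struct}, and identify $\Lambda$ with $L_\mu$. Every conjugate of $\pi$ has absolute value between $e^{-\delta}p^{1/(2g)}$ and $e^{\delta}p^{1/(2g)}$. So every conjugate of $\tau(b)$ has absolute value between $e^{-g\delta}\sqrt p$ and $e^{g\delta}\sqrt p$. As $\alpha\,\tau(b)$ is totally positive, part (d) shows that $Q(x)=\langle x,x\rangle/\sqrt p$ satisfies \eqref{close}.

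Let $h,N,c$ be the data attached to $(\mu,\Omega_\mu)$. By (b), we may regard $c$ as an endomorphism of $E^0$. By (c), and because $\ga$ is prime to $N$, the left-hand side of \eqref{target} is $\Lambda(N,c)$. Thus $\Lambda(N,c)=\sqrt N\,hL_\mu$ is similar to $(hL_\mu,Q)\in W_\mu$, and Lemma \ref{isog} provides $E$.

Now let $h^+,N^+,c^+$ be the data attached to $(\mu,\Omega_\mu^+)$, so that $c^+\in\Z$. In the same way $\Lambda(N^+,c^+)=\sqrt{N^+}\,h^+L_\mu$. Since $h^+$ preserves $M_\R^+$, part (a) gives $\Lambda(N^+,c^+)\cap\Lambda^+=\sqrt{N^+}\,h^+L_\mu^+$. This lattice lies in $W_\mu^+$, and Lemma \ref{isog} provides $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Each $L_\mu$ is a $\Z[\zeta]$-module of rank $2$ on which $\zeta$ acts isometrically. Suppose that none of them has the stated property. Then for every $\mu\in\cM$ there are $h_\mu\in\cG$ and a neighbourhood $W_\mu$ of $h_\mu L_\mu$ containing no lattice $\MW(E_\ell/\F_{p^2}(t))$. This contradicts Theorem \ref{approx}.
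\end{proof}

\subsection{The Minkowski--Hlawka bound}

It remains to find a dense lattice in each orbit. We use Siegel's mean value theorem over a number field $k$, in the following form. Let $L\subset k^2$ be a finitely generated $\cO_k$-module of rank $2$, and let $\mathcal B\subset k_\R^2$ be a bounded measurable set. Then the number of nonzero points of $hL$ in $\mathcal B$ has mean value $\mathrm{vol}(\mathcal B)/\mathrm{covol}(L)$ for the invariant probability measure on $\SL_2(k_\R)/\SL(L)$. This is Weil's adelic formula \cite[Chap.~III]{Wei}, applied to the indicator function of $\mathcal B\times(L\otimes\widehat\Z)$ and combined with strong approximation for $\SL_2$.

The next lemma is the argument of \cite{Ven}.

\begin{lemm}\label{siegel}
For every model $\mu$ there are $h\in\cG$ and $h^+\in\cG^+$ such that
\[\Delta(hL_\mu)>2\ell\cdot2^{-(2\ell-2)},\qquad\Delta(h^+L_\mu^+)>2\cdot2^{-(\ell-1)}.\]
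\end{lemm}

\begin{proof}
Let $(k,L)$ be $(K,L_\mu)$ or $(K^+,L_\mu^+)$. Let $n$ be the $\Z$-rank of $L$, and let $\nu$ be the number of roots of unity in $k$, namely $2\ell$ or $2$. Put $Z=\sum_{d\ge1}d^{-n}$ and choose $V$ with $\nu<V<\nu Z$. Let $\mathcal B\subset L\otimes\R$ be the ball for $Q_\mu$ centred at $0$ with volume $V\cdot\mathrm{covol}(L)$.

Apply the mean value theorem to the balls $d^{-1}\mathcal B$ and use M\"obius inversion; the resulting series converges absolutely. We find that the number of primitive vectors of $hL$ in $\mathcal B$ has mean value $V/Z<\nu$. The roots of unity of $k$ preserve $Q_\mu$ and $hL$, and they act freely on nonzero vectors. So this number is always a multiple of $\nu$, and it must vanish for some $h$. For that $h$, the ball $\mathcal B$ contains no nonzero vector of $hL$. Hence $\Delta(hL)\ge2^{-n}V>\nu\,2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
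For each $\mu\in\cM$, take $h_\mu$ and $h_\mu^+$ as in Lemma \ref{siegel}. Let $W_\mu$ be the set of similarity classes of rank $n=2\ell-2$ with $\Delta>2\ell\cdot2^{-n}=(n+2)\,2^{-n}$. Let $W_\mu^+$ be the set of classes of rank $n=\ell-1$ with $\Delta>2^{1-n}$. These sets are open and contain $h_\mu L_\mu$ and $h_\mu^+L_\mu^+$ respectively. Theorem \ref{approx} now gives (i) and (ii).
\end{proof}

\end{document}
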